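\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\renewcommand{\H}{\mathcal{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\RG}{\mathcal{R}}
\newcommand{\Lin}{\mathcal{L}}
\newcommand{\Pro}{\mathcal{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Bl}{\operatorname{Bl}}
\newcommand{\Tr}{\operatorname{Tr}}

\title{Rational Conformal Field Theories, Local Heat Kernels and Finite Lattice Models}
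\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that diagonal rational conformal field theories are scaling limits of lattice models with finitely many states per link. Let $\A$ be a completely rational conformal net whose sectors have finite-dimensional energy eigenspaces. We find an integer $d$ and two positive matrices on $\C^d\otimes\C^d$, independent of the size of the system, which define a brickwork transfer matrix. Along geometric sequences of sizes its rescaled spectrum converges to the scaling dimensions of the diagonal theory of $\A$, with their multiplicities. Correlation functions of local lattice observables converge to those of all scaling fields up to any prescribed dimension. The proof writes the conformal heat kernel as a circuit of bounded local operators, truncates the circuit inside type I factors, and controls the error by a convergent renormalization group with the conformal theory as an exact fixed point.
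\end{abstract}

\section*{Introduction}

Two-dimensional conformal field theory (CFT) is meant to describe critical lattice models at large distances. The eigenvalues $t_0\geq t_1\geq\dots$ of the transfer matrix on a circle of $N$ cells should satisfy $t_k/t_0\approx e^{-2\pi\Delta_k/N}$, where the $\Delta_k$ are the scaling dimensions \cite{Car86}. Rescaled lattice correlation functions should tend to those of the scaling fields. Rational CFTs are now constructed in large numbers by algebraic means, and this leads to the converse question. \emph{Does every rational CFT arise in this way from a local lattice model with finitely many states?} Versions of the question go back to Koo and Saleur \cite{KS94}, and it is central to the programs of Jones \cite{Jon18} and of Shokrian Zini and Wang \cite{ZW18}.

Proofs of convergence are available for particular models, above all for those related to free fields. Examples are the Ising model \cite{CHI15}, its small non-integrable perturbations \cite{GGM12}, and theories built from lattice fermions \cite{OS23}. The general constructions known to us give up finiteness in one way or another. K\"onig and Scholz \cite{KS17} approximate correlation functions by matrix products whose size grows with the required precision. Brehm and Runkel \cite{BR22} and Cheng, Chen, Gu and Hung \cite{CCGH} obtain tensor networks from a rational CFT, with infinite-dimensional spaces on the links, and study truncations of them. Jones, Sopenko and Thorngren \cite{JST26} put infinite-dimensional lattice degrees of freedom on conformal nets. The difficulty is that a critical model is unstable. A fixed truncation error, however small, is amplified at large distances, and one has to show that it can be compensated exactly. Kennedy and Rychkov \cite{KR22} have proposed to attack such questions through a rigorous renormalization group for tensor networks.

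Our starting point is the work of Carpi, Conti, Hillier and Weiner \cite{CCHW} on the universal C*-algebra of a conformal net. They showed that global operators can be assembled from finitely many local ones, by two mechanisms. The type I factors supplied by the split property recover the algebra of all bounded operators \cite[Theorem 2.11]{CCHW}. And the heat kernel $e^{-tL_0}$ is a finite product of bounded local operators \cite[Theorem 2.16]{CCHW}, a fact that was later used to prove the split property \cite{MTW18}. We read these two statements together. The type I factors are the spins of a chain, and the local factors of the heat kernel are the gates of an exact transfer matrix. Such a factorization exists at every scale. Passing from one scale to the next is therefore a renormalization group transformation whose fixed point is known exactly.

We use this to answer the question for the diagonal theory of any completely rational conformal net with finite-dimensional energy eigenspaces (Theorem \ref{main}). There are positive matrices $\mathsf P,\mathsf E$ on $\C^d\otimes\C^d$ such that the transfer matrix $\mathsf T_N=\mathsf E^{\otimes N}\mathsf P^{\otimes N}$, with the two layers shifted by one spin, satisfies
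\[
\frac{N}{2\pi}\log\frac{t_0(N)}{t_k(N)}\longrightarrow\Delta_k\qquad\text{for every }k .
\]
Here $N=mL^n$, with $L$ a universal integer, $m$ arbitrary and $n\to\infty$. The correlation functions converge as well. No integrability or free field realization is needed, and marginal operators are allowed. The result covers the diagonal unitary minimal models, the three-state Potts theory and the diagonal WZW models. By \cite{OAI26} it covers the diagonal theory of every simple unitary strongly rational vertex operator algebra.

The main analytic point is that a local heat kernel acts compactly on the observables in its interior (Proposition \ref{compact}). This makes the truncation error small in norm. It also shows that the linearized renormalization group has only finitely many eigenvalues above any positive threshold (Proposition \ref{linear}). Finitely many counterterms then suffice to put the truncated model on a stable manifold of the fixed point.

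Several tools are borrowed. We handle the local factors of the heat kernel through the semigroup of annuli of Henriques and Tener \cite{HT24,HT25b}. The rotation argument in Proposition \ref{compact} adapts their construction of point insertions \cite{HT25a}. Proposition \ref{sites} is a version of the discretization in \cite{JST26}. The polymer bookkeeping follows the method of Brydges and Yau \cite{BY90}. What we add is a renormalization group around a general interacting fixed point, and its use to remove the truncation error. The limits of the result are listed in Remark \ref{limits}.

\section{Preliminaries on conformal nets and annuli}\label{sec:prelim}

Intervals are compact. We write $x\propto y$ if $x$ and $y$ agree up to a nonzero scalar. The letters $C$ and $\Gamma$ denote positive constants whose values may change.

\subsection*{The diagonal theory}

Let $\A$ be a nontrivial completely rational conformal net on $S^1$ \cite{KLM}, with sectors $\H_\lambda$. We assume throughout that \emph{$L_0$ has finite-dimensional eigenspaces in every sector}. In the vacuum sector this is automatic \cite[Theorem B]{HT26}.

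The \emph{diagonal theory} of $\A$ is the Longo--Rehren extension of $\A\otimes\A$. It is a local conformal net on the two-dimensional cylinder, acting on $\H=\bigoplus_\lambda\H_\lambda\otimes\H_{\bar\lambda}$ with vacuum vector $\Omega$ \cite{LR95,KL04}. Let $\B(I)$ be the algebra of the double cone whose base is an interval $I$ of the time-zero circle. We need the following known properties.

\begin{itemize}
\item[(B1)] The net $\B$ is isotonous, local, additive, irreducible and continuous from inside and outside. The vector $\Omega$ is cyclic and separating for each $\B(I)$.
\item[(B2)] There are two commuting stress-energy tensors, affiliated with $\B(I)$ when smeared in $I$. Together they implement the diffeomorphisms of the time-zero circle. A diffeomorphism which is the identity on $I$ acts trivially on $\B(I)$.
\item[(B3)] The chiral Hamiltonians $L_0^\pm$ have spectrum in $q^{-1}\{0,1,2,\dots\}$ for some integer $q$ \cite{GL96,Vaf88}. The operator $H=L_0^++L_0^-$ has compact resolvent and kernel $\C\Omega$.
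\end{itemize}
The eigenvalues $0=\Delta_0<\Delta_1\leq\Delta_2\leq\dots$ of $H$, listed with multiplicity, are the \emph{scaling dimensions}.

By (B2) we may speak of $\B(I)$ for $I\subset\R$, and orientation preserving embeddings of intervals induce embeddings of algebras. We write $\tau_x$ for translations and $\delta_s$ for dilations. For each $N>0$ the algebras of the intervals of $\R/N\Z$ act on $\H$ through $x\mapsto e^{2\pi ix/N}$.

The last property is the local isomorphism between the diagonal theory and the corresponding boundary theory \cite[Theorem 4.1]{LR04}. Regard $\A$ as a net on the real line, in its vacuum representation.
\begin{itemize}
\item[(B4)] For $[x,y]$ inside any fixed bounded interval there are isomorphisms
\[
\B([x,y])\simeq\A([-e^x,e^x])'\cap\A([-e^y,e^y]),
\]
compatible with inclusions and with the chiral subalgebras.
\end{itemize}
Localized diffeomorphisms are implemented in the chiral subalgebras. Hence these isomorphisms carry $\tau_t$ to the dilation of $\A$ by $e^t$.

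\subsection*{Annuli}

An \emph{annulus} $\gamma\to\gamma'$ is a pair of smoothly parametrized Jordan curves in $\C$, the first enclosed by the second, taken up to conformal equivalence. The curves may touch. An annulus is always equipped with a homotopy class of isotopies from $\gamma$ to $\gamma'$. Annuli are composed by conformal welding.

We use the following results of Henriques and Tener, see \cite{HT24}, \cite[Theorems 5.5 and 6.4, Section 7]{HT25b} and \cite{HT25a}. Let $\pi_+$ be the action of annuli through the first stress-energy tensor. Let $\pi_-$ be the action of their mirror images through the second.

\begin{itemize}
\item[(A1)] The operators $\pi_\pm(A)$ are bounded, nonzero and defined up to scalars. Welding corresponds to the product, and exchanging the boundary curves by reflection corresponds to the adjoint. Annuli without interior act as diffeomorphisms. The round annulus with parameter $z$ acts as $z^{L_0^+}$, respectively $\bar z^{L_0^-}$. A change of homotopy class multiplies $\pi_\pm(A)$ by a power of $e^{2\pi iL_0^\pm}$.
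\item[(A2)] $\pi_\pm(A)$ is the time-ordered exponential of the stress-energy tensor along any monotone isotopy in the given class. If the curves agree outside $I$ and the class is that of an isotopy stationary there, then $\pi_\pm(A)\in\B(I)$.
\item[(A3)] If a monotone isotopy depends holomorphically on a parameter, then locally $\pi_+(A)$ can be chosen holomorphic, and $\pi_-(A)$ antiholomorphic, in that parameter.
\item[(A4)] Let $u^\pm_\gamma$ implement the diffeomorphism that compares $\gamma$ with the boundary values of a Riemann map of the disc it encloses. Then $\pi_\pm(\gamma\to\gamma')u_\gamma^\pm\Omega\propto u^\pm_{\gamma'}\Omega$.
\end{itemize}
After reparametrizing its inner boundary, any annulus can be extended outwards to a round one. So $\pi_\pm(A)$ is injective, and by taking adjoints it has dense range.

\subsection*{Slices}

A \emph{slice} is a smooth real function $u$ on $\R/N\Z$. It defines the curve $x\mapsto\exp(2\pi(u(x)+ix)/N)$. For slices $u\leq v$ let $E(v,u)=\pi_+(A)\pi_-(A)$, where $A$ is the annulus between them, with the linear isotopy. Then
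\begin{gather}
E(v',v)E(v,u)\propto E(v',u),\qquad E(v,u)^*\propto E(-u,-v),\label{cocycle}\\
E(u+t,u)\propto e^{-2\pi tH/N}\quad\text{for constant }u.\notag
\end{gather}
If $u=v$ outside $I$, then $E(v,u)\in\B(I)$. By (A2) this element depends, up to a scalar, only on the restrictions of $u$ and $v$ to $I$, and not on $N$. We call it a \emph{local heat kernel}. It is unchanged when a constant is added to both slices. It is covariant under $\tau_x$, and under $\delta_s$ if the region between the graphs is dilated in both directions.

\section{Type I factors and local heat kernels}\label{sec:local}

We first divide the circle into spins.

\begin{proposition}\label{sites}
Let $\eta=1/20$. There are mutually commuting type ${\rm I}_\infty$ factors
\[
F_k\subset\B([\tfrac k4-\eta,\tfrac{k+1}4+\eta]),\qquad F_{k+1}=\tau_{1/4}(F_k),\qquad k\in\Z,
\]
such that $F_k\vee\dots\vee F_{k+3}$ contains $\B([\frac k4+\eta,\frac k4+1-\eta])$. For every integer $N\geq3$ the $4N$ factors on $\R/N\Z$ generate $B(\H)$.
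\end{proposition}

\begin{proof}
Write $\A_x=\A([-e^x,e^x])$. By the split property there is a type I factor $R_0$ with $\A_{-\eta}\subset R_0\subset\A_\eta$. Let $R_k$ be its dilate by $e^{k/4}$, so that $R_k\subset R_{k+1}$, and put $F_k=R_k'\cap R_{k+1}$. These are commuting type I factors, and
\[
F_k\subset\A_{k/4-\eta}'\cap\A_{(k+1)/4+\eta},\qquad
\bigvee_{i=0}^3F_{k+i}=R_k'\cap R_{k+4}\supset\A_{k/4+\eta}'\cap\A_{k/4+1-\eta}.
\]
Each $F_k$ contains a local algebra and so is infinite. Transport $F_0$ to $\B$ by (B4) and translate it. The last assertion follows from additivity and irreducibility.
\end{proof}

The next proposition is the only place where the spectrum of $H$ enters the local analysis.

\begin{proposition}\label{compact}
Let $G=E(v,u)\in\B(I)$ be a local heat kernel, and let $J\subset I$ be an interval on which $u<v$. Then the map $\B(J)\to\B(I)$, $b\mapsto G^*bG$, is a norm limit of normal maps of finite rank.
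\end{proposition}

\begin{proof}
Up to a scalar, $G^*G$ is the operator of the annulus obtained by welding that of $G$ to its reflection. Realize it in the plane as $\gamma_0\to\gamma_1$, with $\gamma_0$ the standard unit circle, and let $\gamma$ be the seam. There is a monotone isotopy from $\gamma_0$ through $\gamma$ to $\gamma_1$ which is stationary outside $I$.

The arc $\gamma(J)$ lies in a component of the interior of the annulus, and this component is simply connected. Let $\psi$ be a conformal embedding of the open unit disc $\mathbb D$ into it whose image contains $\gamma(J)$. Choose $r<1$ and a parametrized Jordan curve $\sigma\subset\psi(r\mathbb D)$ which is enclosed by $\gamma$ and agrees with $\gamma$ near $J$. Let $\chi$ be smooth and non-increasing, equal to $1$ on $[0,r]$ and to $0$ near $1$. Put
\[
h_\zeta(\psi(z))=\psi(e^{\zeta\chi(|z|)}z),\qquad h_\zeta=\mathrm{id}\ \text{ outside }\psi(\mathbb D).
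\]
For some $\epsilon>0$ and all $\zeta$ with $\operatorname{Re}\zeta<\epsilon$ this is a diffeomorphism of the plane, and it depends holomorphically on $\zeta$. Apply it to the isotopy, and define
\[
X_{\zeta,\zeta'}(b)=c\;\pi_+(h_\zeta\gamma\to\gamma_1)\,\pi_-(h_{\bar\zeta'}\gamma\to\gamma_1)\;b\;
\pi_+(\gamma_0\to h_\zeta\gamma)\,\pi_-(\gamma_0\to h_{\bar\zeta'}\gamma).
\]
By (A1) the scalar $c$ can be fixed by requiring $X_{\zeta,\zeta'}(1)=G^*G$. By (A2) and (A3), $X$ is a holomorphic function with values in the normal maps from $\B(J)$ to $\B(I)$. Clearly $X_{0,0}(b)=G^*bG$.

We compute $X_{\zeta,\zeta'}(b)\Omega$. The map $h_\zeta$ is conformal on the disc bounded by $\sigma$. So (A4) gives
\[
\pi_+(\gamma_0\to h_\zeta\gamma)\Omega\propto\pi_+(h_\zeta\sigma\to h_\zeta\gamma)u_\sigma^+\Omega .
\]
The operator $\pi_+(h_\zeta\sigma\to h_\zeta\gamma)$ commutes with $b$, because the two curves agree near $J$. Moving it to the left of $b$ produces the annulus $h_\zeta\sigma\to\gamma_1$. Take $\rho<1$ with $re^\epsilon<\rho$, decreasing $\epsilon$ if necessary, and cut this annulus along the curves $\psi(e^\zeta rS^1)$ and $\psi(\rho S^1)$. The inner piece is isomorphic to $\sigma\to\psi(rS^1)$. The middle piece is round with parameter $e^\zeta r/\rho$. The outer piece does not depend on $\zeta$. All homotopy classes vary continuously with $\zeta$, so the ambiguity in (A1) is a constant factor.

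The same applies to $\pi_-$. We obtain
\begin{equation}\label{vector}
X_{\zeta,\zeta'}(b)\Omega=V_0\,(r/\rho)^He^{\zeta L_0^++\zeta'L_0^-}\xi(b),
\end{equation}
where $V_0$ is bounded and injective and
\[
\xi(b)=\pi_+(\sigma\to\psi(rS^1))\,\pi_-(\sigma\to\psi(rS^1))\,b\,u_\sigma^+u_\sigma^-\Omega .
\]
A priori \eqref{vector} holds up to a scalar independent of $b$. Taking $b=1$, for which $\xi(1)\propto\Omega$, shows that the scalar is constant.

Since $\Omega$ separates $\B(I)$, equation \eqref{vector} and (B3) show that $X$ has period $2\pi iq$ in each variable. It therefore has an absolutely norm convergent Laurent expansion
\begin{equation}\label{laurent}
X_{\zeta,\zeta'}=\sum_{h,h'}e^{h\zeta+h'\zeta'}X^{h,h'},
\end{equation}
with normal coefficients. By \eqref{vector}, $X^{h,h'}(b)\Omega$ lies in the image under $V_0$ of the joint eigenspace of $(L_0^+,L_0^-)$ for $(h,h')$. This space is finite-dimensional and $\Omega$ is separating, so $X^{h,h'}$ has finite rank. Now set $\zeta=\zeta'=0$.
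\end{proof}

\begin{corollary}\label{cutoff}
In this situation, if projections $Q_n\in\B(J)$ increase to $1$, then $\|(1-Q_n)G\|\to0$.
\end{corollary}

\begin{proof}
We have $\|(1-Q_n)G\|^2=\|G^*(1-Q_n)G\|$. A normal map of finite rank sends $1-Q_n$ to a sequence tending to zero in norm.
\end{proof}

Put $J_0=[-\frac1{20},\frac1{20}]$. Let $p\geq0$ be a smooth function which is positive exactly in the interior of an interval $I$. Suppose that the region $|t|<p(x)$ contains the disc of radius $1/10$ about the origin. For $G=E(0,-p)$ write $\Phi_p(b)=G^*bG$.

\begin{proposition}\label{fields}
\begin{itemize}
\item[$(1)$] For $b\in\B(J_0)$ and $0<s\leq1$ there is an absolutely convergent expansion
\[
\Phi_p(\delta_sb)=\sum_\Delta s^\Delta\,\varphi_{\Delta,b}(p),
\]
where $\Delta$ runs over the eigenvalues of $H$. For fixed $\Delta$ the coefficients form a space isomorphic to $\ker(H-\Delta)$.
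\item[$(2)$] $\Phi_p(\B(J_0))$ is $\sigma$-weakly dense in $\B(I)$.
\end{itemize}
\end{proposition}

\begin{proof}
In the preceding proof the interior of the annulus is now the region $|t|<p(x)$, and the seam is the real axis. Choose $\psi$ real on the real axis, with $\psi(0)=0$. For real $\zeta$ the map $h_\zeta$ then merely reparametrizes the seam by a diffeomorphism $g_\zeta$. Hence $X_{\zeta,\zeta}(b)=\Phi_p(g_\zeta(b))$.

(1) Take $\psi(z)=z/10$. Then $g_\zeta$ is the dilation by $e^\zeta$ on $J_0$, and the expansion is \eqref{laurent}. By \eqref{vector}, the coefficient of $s^\Delta$ determines, and is determined by, the component of $\xi(b)$ in $\ker(H-\Delta)$. Every vector in this eigenspace occurs, since $\xi(\B(J_0))$ is dense by (B1).

(2) Let a normal functional vanish on $\Phi_p(\B(J_0))$, and let $b\in\B(J)$ with $J$ in the interior of $I$. Take $\psi$ to be a Riemann map. For $\zeta$ real and very negative we have $g_\zeta(J)\subset J_0$, so the functional vanishes on $X_{\zeta,\zeta}(b)$. By holomorphy it vanishes on $X_{0,0}(b)=G^*bG$. By inner continuity it vanishes on $G^*\B(I)G$. This space is $\sigma$-weakly dense because $G$ is injective.
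\end{proof}

We call $\varphi=\varphi_{\Delta,b}$ a \emph{scaling field of dimension $\Delta$}. This is the usual description of pointlike fields by short distance limits, cf.\ \cite{FJ96}, and (1) is the state-field correspondence.

Let $z_i=(x_i,t_i)$ be distinct points of $(\R/m\Z)\times\R$, with $t_1\leq\dots\leq t_l$, and put $b_i(s)=\tau_{x_i}\delta_s(b_i)$. Consider the function
\begin{equation}\label{corr}
\langle\Omega,\,b_l(s_l)\,e^{-2\pi(t_l-t_{l-1})H/m}\cdots e^{-2\pi(t_2-t_1)H/m}\,b_1(s_1)\Omega\rangle .
\end{equation}
Surround the points by small disjoint regions of the above type, and use \eqref{cocycle} and Proposition \ref{fields}. This shows that \eqref{corr} has a convergent expansion in powers of the $s_i$ when these are small. If $\varphi_i$ is the field of dimension $\Delta(i)$ defined by $b_i$, the coefficient of $\prod_is_i^{\Delta(i)}$ is the \emph{Euclidean correlation function} $\langle\varphi_1(z_1)\cdots\varphi_l(z_l)\rangle_m$.

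\section{The heat kernel circuit and its renormalization}\label{sec:rg}

From now on all circumferences are integers not less than $20$.

\subsection*{Gates and insertions}

Fix a smooth even function $w:\R\to[0,\frac12]$ of period $1$. We require $w(x)=\frac12$ exactly when $\operatorname{dist}(x,\Z)\leq\frac1{10}$, and $w(x)=0$ exactly when $\operatorname{dist}(x,\Z)\geq\frac25$. The graphs of $\pm w$ cut the strip $|t|\leq\frac12$ into bounded pieces. Choose, compatibly with integer translations, local heat kernels
\begin{align*}
G_j&\in\B([j-\tfrac25,j+\tfrac25])&&\text{for the piece }-w\leq t\leq0,\\
D_j&\in\B([j+\tfrac1{10},j+\tfrac9{10}])&&\text{for the piece }-\tfrac12\leq t\leq-w,
\end{align*}
and put $P_j=G_j^*G_j$. By \eqref{cocycle}, on $\R/N\Z$ we have
\begin{equation}\label{row}
\prod_jD_j^*\,\prod_jP_j\,\prod_jD_j=c_N\,e^{-2\pi H/N},\qquad c_N>0 .
\end{equation}
This is the local factorization of the heat kernel that we shall use. We call it a \emph{row}, and we call $D_j,P_j,D_j^*$ the \emph{standard gates}.

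Stack one row at each integer height $r$. The pairs $(j,r)$ are called \emph{cells}. In row $r$ the gate $P_j$ has \emph{centre} $(j,r)$, the gate $D_j$ has centre $(j+\frac12,r-\frac12)$, and $D_j^*$ has centre $(j+\frac12,r+\frac12)$.

For integers with $b-a\geq2\ell\geq0$, the \emph{lens} $\Lambda(a,b;\ell)$ consists of the gates in the rows $|r|\leq\ell$ whose centres $(x,t)$ satisfy $a+|t|\leq x\leq b-|t|$. These gates fill a region $|t|\leq p(x)$. The \emph{profile} $p$ is smooth, is positive exactly on $(a-\frac25,b+\frac25)$, and equals $\ell+\frac12$ on $[a+\ell,b-\ell]$. We write $\B(\Lambda)=\B([a-\frac25,b+\frac25])$. Gates with disjoint supports commute. So the product of the rows can be reordered in such a way that the gates of a lens are consecutive, with the remaining gates of the lower half before them and those of the upper half after them.

A \emph{run} is a horizontal segment $[a,b]\times\{r\}$ of cells. Its gates and its algebra are those of $\Lambda(a,b;0)$, moved to row $r$. On a cylinder a whole row is also a run, with algebra $B(\H)$.

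For a finite set $X$ of cells, let $\M(X)$ be the projective tensor product of the algebras of its maximal runs. Its elements are called \emph{insertions}. An elementary tensor prescribes that the gates of each run be replaced by the given operator. A row with replacements $b_1,\dots,b_k$ becomes
\[
c_N^{-1}\,\prod\nolimits'D_j^*\;\Big(b_1\cdots b_k\prod\nolimits'P_j\Big)\prod\nolimits'D_j ,
\]
where the primed products run over the gates that were not replaced. The \emph{amplitude} of an insertion, over a stretch of rows of a cylinder containing $X$, is the product of these operators in order of height. It extends to a bounded linear map $\M(X)\to B(\H)$.

Two sets of cells \emph{touch} if they contain cells at $\ell^\infty$-distance at most $1$. If $X$ and $Y$ do not touch, then $\M(X\cup Y)=\M(X)\hat\otimes\M(Y)$. Reflecting the rows and taking adjoints defines an antilinear involution $\Theta$ on insertions.

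We fix the lens $\Lambda_0=\Lambda(-6,6;2)$ and the rectangle $\Pi=[-6,6]\times[-2,2]$, which has $65$ cells. Let $\Pi_y$ be the translate of $\Pi$ centred at $y$. Write $\Phi=\Phi_p$ for the profile of $\Lambda_0$, normalized so that $\Phi(1)$ is the product of its gates. We shall use three operations.
\begin{itemize}
\item \emph{Enlargement.} For $X\subset Y$, multiplication by the additional standard gates gives a map $\M(X)\to\M(Y)$ of norm at most $\Gamma^{|Y|}$.
\item \emph{Evaluation.} If the runs of $X$ lie in a lens $\Lambda$, then multiplying everything in $\Lambda$ gives a map $\ev_\Lambda:\M(X)\to\B(\Lambda)$.
\item \emph{Reinsertion.} For $v\in\B(\Lambda_0)$ define $\iota(v)\in\M(\Pi)$ as follows. In the central run put $v$. In each other run put the product of those of its gates which are not in $\Lambda_0$.
\end{itemize}
Enlargement preserves amplitudes. So does $\iota\circ\ev_{\Lambda_0}$, by the reordering just described. This remains true in the presence of further insertions which do not touch $Y$, respectively $\Pi$. All three operations commute with $\Theta$.

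\subsection*{Change of scale}

Let $L=3125$ and $\ell=(L-1)/2$. For a cell $y$ let $[y]$ be the cell nearest to $y/L$. The cells with given $[y]$ form a \emph{block}. Put
\[
\hat X=\{[y]+(e,0):\ y\in X,\ e=-1,0,1\}.
\]

\begin{lemma}\label{block}
There are linear maps $\Bl:\M(X)\to\M(\hat X)$ of norm at most $\Gamma^{|\hat X|}$ with the following properties. The amplitude of $f$ on the cylinder of circumference $LN$ equals the amplitude of $\Bl f$ on the cylinder of circumference $N$, over the corresponding rows. The maps commute with $\Theta$ and with translations by whole blocks. They are multiplicative when the sets $\hat X$ do not touch.
\end{lemma}

\begin{proof}
Consider a maximal run $[a,b]$ of $\hat X$, say in row $0$, which is not a whole row. Then $b-a\geq2$. The runs of $X$ that give rise to it lie in $\Lambda=\Lambda(La,Lb;\ell)$. Let $p$ be the profile of $\Lambda$, and let $p'$ be the profile of the run $[a,b]$, dilated by $L$. We have $p\leq p'$, with equality on $[La+\ell,Lb-\ell]$. So $E(-p,-p')$ is represented by $W=W_-W_+$, where $W_\pm$ are translates of two fixed local heat kernels at the two ends. On this run define
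\[
\Bl f=\kappa\,\delta_{1/L}\big(W^*\ev_\Lambda(f)W\big).
\]
By \eqref{cocycle} there is a unique $\kappa>0$ for which standard gates are sent to standard gates.

We check that $\kappa\leq\Gamma^{b-a}$. Let $Z$ be the product of the gates in the lower half of $\Lambda$, with $G_j$ in place of $P_j$ in the central row. Let $Z'$ be the corresponding product for the dilated run. Then $Z'=cZW$ and $\kappa=|c|^2$. Now increase $b$ by one. This multiplies $Z$ and $Z'$ on the right by translates $Y$ and $Y'$ of fixed operators, and $Y$ commutes with $W_-$. The operators $YW_+^{\rm new}$ and $W_+^{\rm old}Y'$ represent the same local heat kernel. They are thus proportional, with a constant independent of $a$ and $b$. So $\kappa$ is multiplied by a fixed number. The number of gates in $\Lambda$ is $O(b-a)$, and the norm bound follows.

Next we compare amplitudes in one row of $\hat X$, with runs indexed by $i$. The $L$ original rows multiply to $R^*\big(\prod_i\ev_{\Lambda_i}f\big)R$, where $R\propto E(-\sum p_i,-L/2)$. The dilated new row is
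\[
R'^*\Big(\prod_i\kappa_iW_i^*\ev_{\Lambda_i}(f)W_i\Big)R',\qquad R'\propto E\Big(-\sum p_i',-L/2\Big).
\]
Since $R\propto(\prod_iW_i)R'$, the two expressions are proportional, with a constant independent of $f$. For standard gates both normalized amplitudes equal $e^{-2\pi H/N}$. Hence they agree for all $f$.

If a run of $\hat X$ is a whole row, let $\Bl f$ be the product of the $L$ original rows, taken without normalization and multiplied by $c_N/c_{LN}^L$. To bound this factor, apply the last computation to a run omitting exactly one cell. Then $R$ and $R'$ consist of a fixed set of gates near the gap. So $c_N/c_{LN}^L$ is a constant times $\kappa$, and is at most $\Gamma^N$. The remaining assertions are clear from the construction.
\end{proof}

\subsection*{The renormalization group map}

A \emph{polymer} is a nonempty finite set of cells, connected under the relation of touching. An \emph{activity} $K$ assigns an element $K(X)\in\M(X)$ to each polymer. For $\alpha\geq1$ put
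\[
\|K\|_\alpha=\sup_y\sum_{X\ni y}\alpha^{|X|}\|K(X)\| .
\]
Suppose that $K$ lives on finitely many rows of a cylinder. Its \emph{amplitude} is the sum of the amplitudes of $\bigotimes_iK(X_i)$ over all families of mutually non-touching polymers, including the empty family. The activity $0$ describes the conformal theory.

Call $X$ \emph{small} if $|X|\leq L$, and \emph{large} otherwise. For $x\in X$ define a polymer on the next scale by
\[
X_x^*=\Pi_{[x]}\quad(X\text{ small}),\qquad X_x^*=\bigcup_{y\in X}\Pi_{[y]}\quad(X\text{ large}).
\]
In both cases $\hat X\subset X_x^*$. For small $X$ the runs of $\hat X$ lie in the translate of $\Lambda_1=\Lambda(-3,3;1)$ centred at $[x]$.

A polymer is covered by a walk with fewer than $2|X|$ steps, and $L$ consecutive positions of a walk meet at most four blocks. So a large polymer meets at most $12|X|/L$ blocks, and
\begin{equation}\label{shrink}
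|X_x^*|\leq65\cdot12\,|X|/L\leq|X|/4\qquad(X\text{ large}).
\end{equation}
The same walks show that at most $64^k$ polymers with $k$ cells contain a given cell.

\begin{definition}\label{defRG}
For an activity $K$ and a polymer $Y$ let
\[
\RG K(Y)=\sum T\Big(\bigotimes_i\frac{K(X_i)}{|X_i|}\Big).
\]
The sum runs over the families of pairs $(X_i,x_i)$ with $x_i\in X_i$, the $X_i$ mutually non-touching, and $\bigcup_i(X_i)^*_{x_i}=Y$. If the family consists of one small polymer, $T$ is $\Bl$ followed by the translate of $\iota\circ\ev_{\Lambda_0}$ centred at $[x_1]$. In all other cases $T$ is $\Bl$ followed by enlargement to $Y$.
\end{definition}

The map $\RG$ commutes with $\Theta$ and preserves translation invariance. It is \emph{local}: $\RG K(Y)$ depends only on the $K(X)$ with $[X]\subset Y$, and each family contributing to $Y$ has $[X_i]\subset Y$ for all $i$.

\begin{proposition}\label{estimate}
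\begin{itemize}
\item[$(1)$] If $K$ lives on finitely many rows of a cylinder, then $K$ and $\RG K$ have the same amplitude over corresponding stretches of rows containing their supports.
\item[$(2)$] There is $\alpha_0>1$ such that, for every $\alpha\geq\alpha_0$, the map $\RG$ is holomorphic from a ball around $0$ for $\|\cdot\|_\alpha$ to the activities with norm $\|\cdot\|_{\alpha^2}$. On this ball $\|\RG K\|_{\alpha^2}\leq C_\alpha\|K\|_\alpha$. The radius and $C_\alpha$ are the same for the plane and for all cylinders.
\end{itemize}
\end{proposition}

\begin{proof}
(1) Write $K(X)=\sum_{x\in X}K(X)/|X|$, and sort the terms of the amplitude by the connected components $Y$ of $\bigcup_i(X_i)^*_{x_i}$. Polymers belonging to different components automatically do not touch. So the sum factorizes over the components. Each map $T$ preserves amplitudes, by Lemma \ref{block} and the properties of enlargement and reinsertion.

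(2) We have $\|T\|\leq\Gamma^{|Y|}$. Put $g=128e\alpha^2\Gamma$ and
\[
\nu=\sup_y\sum_{(X,x):\,X_x^*\ni y}g^{|X_x^*|}\|K(X)\|/|X| .
\]
Choose $\alpha_0$ so that $g^{1/4}\leq\alpha$ for $\alpha\geq\alpha_0$. By \eqref{shrink}, $g^{|X_x^*|}\leq g^{65}\alpha^{|X|}$. If $y\in X_x^*$, then $X$ meets one of $65$ given blocks. Hence $\nu\leq65L^2g^{65}\|K\|_\alpha$.

In Definition \ref{defRG} we have $|Y|\leq\sum_i|(X_i)^*_{x_i}|$. For $\nu\leq1$ this gives
\[
\alpha^{2|Y|}\|\RG K(Y)\|\leq(128e)^{-|Y|}\big(e^{\nu|Y|}-1\big)\leq\nu\,128^{-|Y|}.
\]
The sum over $Y\ni y$ is at most $\nu$. The same bound majorizes the power series that defines $\RG$.
\end{proof}

We fix $\alpha=\alpha_0$ and omit it from the norm. The following observation will be used repeatedly:
\begin{equation}\label{gain}
\|K\|\leq\alpha^{-k}\|K\|_{\alpha^2}\quad\text{if $K$ is supported on polymers with at least $k$ cells.}
\end{equation}

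\subsection*{The linearization}

Consider two Banach spaces of activities on the plane. The space $\X^{\rm inv}$ consists of the translation invariant ones. The space $\X^0$ consists of those supported on polymers containing the origin. The derivative $\Lin=\RG'(0)$ acts on both. For $v\in\B(\Lambda_0)$ we regard $\iota(v)$ as an element of $\X^0$, supported on $\Pi$, or of $\X^{\rm inv}$, supported on all translates of $\Pi$.

\begin{proposition}\label{linear}
On either space the following hold.
\begin{itemize}
\item[$(1)$] The nonzero spectrum of $\Lin$ consists of isolated eigenvalues of finite algebraic multiplicity.
\item[$(2)$] Let $\theta>0$ not be the modulus of an eigenvalue, and let $\Pro$ be the spectral projection for $\{|z|>\theta\}$. Then $\Pro\iota\Phi$ maps $\B(J_0)$ onto the range of $\Pro$.
\end{itemize}
Moreover, if $\varphi\in\B(\Lambda_0)$ is a scaling field of dimension $\Delta$, then $\Lin\iota(\varphi)=L^{-\Delta}\iota(\varphi)$ in $\X^0$.
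\end{proposition}

\begin{proof}
(1) Split the space into the activities supported on small polymers and those supported on large ones. The first summand is invariant, because $\Pi$ is small. On it $\Lin$ is a finite sum of maps $\iota\circ\ev_{\Lambda_0}\circ\Bl$, up to translations. Each of them factors through
\begin{equation}\label{margin}
\B(\Lambda_1)\to\B(\Lambda_0),\qquad v\mapsto G^*vG,
\end{equation}
where $G$ is the local heat kernel between the lower boundaries of $\Lambda_0$ and $\Lambda_1$. Over the support of $\Lambda_1$ these boundaries are at least one row apart. By Proposition \ref{compact}, $\Lin$ is compact on the first summand.

Let $\Lin_1$ be the operator induced on the quotient by this summand. By \eqref{shrink}, $\Lin_1^kK$ depends only on the part of $\Lin K$ supported on polymers with more than $4^{k-1}$ cells. So \eqref{gain} gives $\|\Lin_1^k\|\leq C^k\alpha^{-4^{k-1}}$, and $\Lin_1$ has spectral radius zero. This proves (1). It also shows that the range of $\Pro$ lies in the first summand.

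(2) The operator $\Lin^2$ maps the first summand into $\iota(\B(\Lambda_0))$. For $\X^{\rm inv}$ one step suffices. For $\X^0$ the first step gives rectangles inside the central block, and the second step centres them. Since $\Lin$ is invertible on the range of $\Pro$, that range is contained in $\iota(\B(\Lambda_0))$.

Let $\lambda$ be a linear functional on the range of $\Pro$ which annihilates $\Pro\iota\Phi(\B(J_0))$. Write $\lambda\Pro=\lambda'\Lin$ with $\lambda'$ bounded. The map $v\mapsto\Lin\iota(v)$ is built from multiplications by fixed operators, followed by \eqref{margin}. It is thus a norm limit of normal maps of finite rank, and $\lambda\Pro\iota$ is a normal functional. By Proposition \ref{fields} (2) it is zero. Hence $\lambda=0$.

Finally, $\Pi$ lies in the central block. Blocking and evaluating $\iota\Phi(b)$ multiplies $\Phi(b)$ on both sides by a local heat kernel and its adjoint, and then dilates. The result is proportional to $\Phi(\delta_{1/L}b)$, and the case $b=1$ shows that the constant is $1$. So $\Lin\iota\Phi(b)=\iota\Phi(\delta_{1/L}b)$. Replace $b$ by $\delta_sb$ and compare the coefficients of $s^\Delta$.
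\end{proof}

\section{Finite lattice models and their scaling limit}\label{sec:limit}

Fix $\Delta_*>0$. Choose $\vartheta\in(0,L^{-\Delta_*})$ which is not the modulus of an eigenvalue of $\Lin$ on $\X^0$. Put $\mu=1+\|\Lin|_{\X^0}\|$. Then choose $\theta\in(0,\vartheta/2\mu)$ which is not the modulus of an eigenvalue on $\X^{\rm inv}$.

\subsection*{Truncation and counterterms}

We first turn a modification of the gates into an activity. Assign to the cell $y=(j,r)$ the gates $D_j,P_j,D_j^*$ of row $r$, and suppose that they are replaced by other elements of the same three algebras. In the projective tensor product of these algebras, the new triple is the standard one plus a term $u_y$.

Expand the product of the rows in the $u_y$. Sort the terms by the connected components $Y$ of the union of the corresponding rectangles $\Pi_y$. The factors $u_y$ belonging to $Y$, multiplied by the remaining gates, give an element of $\M(Y)$. If $Y$ comes from a single cell, we evaluate in the translate of $\Lambda_0$ and apply $\iota$ instead. Summing over the terms defines an activity $K^{\rm in}$ with the same amplitude as the modified circuit.

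The counting in Proposition \ref{estimate} (2) shows that $K^{\rm in}$ is holomorphic in $(u_y)$ near $0$, with $\|K^{\rm in}\|_{\alpha^2}\leq C\sup_y\|u_y\|$. If $P_j$ is replaced by $P_j+G_j^*\tau_j(b)G_j$ with $b\in\B(J_0)$, in one cell or in all cells, the term linear in $b$ is $\iota\Phi(b)$.

Let $Q\in F_0$ be a projection of finite rank, and let $Q_k=\tau_{k/4}(Q)$. Put
\[
Q_j^P=Q_{4j-1}Q_{4j}\in\B([j-\tfrac3{10},j+\tfrac3{10}]),\qquad
Q_j^D=Q_{4j+1}Q_{4j+2}\in\B([j+\tfrac15,j+\tfrac45]).
\]
Given $\varepsilon>0$, Corollary \ref{cutoff} applied to $G_j^*$ and $D_j$ allows us to choose $Q$ so that
\[
\|G_j(1-Q_j^P)\|\leq\varepsilon,\qquad\|(1-Q_j^D)D_j\|\leq\varepsilon .
\]
For $s\in[0,1]$ and self-adjoint $b\in\B(J_0)$ with $\|b\|<1$, define
\begin{gather*}
G_j^s=G_j\big(1-s(1-Q_j^P)\big),\qquad D_j^s=\big(1-s(1-Q_j^D)\big)D_j,\\
P_j^{s,b}=(G_j^s)^*\big(1+\tau_j(b)\big)G_j^s\geq0 .
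\end{gather*}
Let $K(s,b)\in\X^{\rm inv}$ be the activity of the circuit with gates $D_j^s$, $P_j^{s,b}$, $(D_j^s)^*$. It is fixed by $\Theta$.

\begin{lemma}\label{tuning}
If $\varepsilon$ is small enough, there is a continuous path $b(s)$, with $b(0)=0$ and $\|b(s)\|\leq C\varepsilon$, such that
\[
\|\RG^kK(s,b(s))\|\leq C\varepsilon\,\theta^k,\qquad k\geq0,\quad s\in[0,1].
\]
The constant does not depend on $\varepsilon$.
\end{lemma}

\begin{proof}
We use the Lyapunov--Perron construction of a stable manifold. Let $\Pro$ be the spectral projection on $\X^{\rm inv}$ for $\{|z|>\theta\}$. Then $\|\Lin^k(1-\Pro)\|\leq C\theta^k$ and $\|\Lin^{-k}\Pro\|\leq C\theta^{-k}$. The map $\mathcal N=\RG-\Lin$ has Lipschitz constant $O(r)$ on the ball of radius $r$. So for small $K'\in\ker\Pro$ the equations
\[
K_k=\Lin^kK'+\sum_{i<k}\Lin^{k-1-i}(1-\Pro)\mathcal N(K_i)-\sum_{i\geq k}\Lin^{k-1-i}\Pro\mathcal N(K_i)
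\]
define a contraction for the norm $\sup_k\theta^{-k}\|K_k\|$. Their solution satisfies $K_{k+1}=\RG K_k$ and $\|K_k\|\leq C\theta^k\|K'\|$. We have $K_0=K'+\sigma(K')$, where $\sigma$ takes values in the range of $\Pro$. The map $\sigma$ commutes with $\Theta$, vanishes at $0$, and has Lipschitz constant $O(r)$ on the ball of radius $r$.

It remains to solve
\[
\Psi(s,b):=\Pro K(s,b)-\sigma\big((1-\Pro)K(s,b)\big)=0 .
\]
By Proposition \ref{linear} (2) there is a finite-dimensional real space of self-adjoint elements of $\B(J_0)$ which $\Pro\iota\Phi$ maps isomorphically onto the $\Theta$-fixed part of the range of $\Pro$. Restrict $b$ to this space. We have $K(s,0)=O(\varepsilon)$, and the derivative of $K(s,b)$ in $b$ is $\iota\Phi+O(\varepsilon+\|b\|)$. Therefore $b\mapsto b-(\Pro\iota\Phi)^{-1}\Psi(s,b)$ is a contraction of a ball of radius $C\varepsilon$. Its fixed point is continuous in $s$ and vanishes at $s=0$.
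\end{proof}

Write $K_k=\RG^kK(s,b(s))$. We now add a source, at $s=1$. For $o\in\B(J_0)$, add $\lambda\,(G_0^1)^*oG_0^1$ to the gate $P_0^{1,b(1)}$ in the cell at the origin. Let $y_k(o)\in\X^0$ be the derivative at $\lambda=0$ of the activity after $k$ steps.

\begin{lemma}\label{source}
If $\varepsilon$ is small enough, then for every scaling field $\varphi$ of dimension $\Delta\leq\Delta_*$ there is $o\in\B(J_0)$ such that $L^{k\Delta}y_k(o)\to\iota(\varphi)$.
\end{lemma}

\begin{proof}
We have $y_0=\iota\Phi(o)+O(\varepsilon\|o\|)$ and $y_{k+1}=(\Lin+\mathcal E_k)y_k$, with $\|\mathcal E_k\|\leq C\varepsilon\theta^k$. For small $\varepsilon$ it follows that $\|y_k\|\leq\mu^k\|y_0\|$. Hence $\|\mathcal E_ky_k\|\leq C\varepsilon(\vartheta/2)^k\|o\|$.

Let $\Pro$ now be the spectral projection on $\X^0$ for $\{|z|>\vartheta\}$, and put
\[
e(o)=\Pro y_0+\sum_{i\geq0}\Lin^{-1-i}\Pro\mathcal E_iy_i=\Pro\iota\Phi(o)+O(\varepsilon\|o\|).
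\]
Then
\[
y_k-\Lin^ke(o)=\Lin^k(1-\Pro)y_0+\sum_{i<k}\Lin^{k-1-i}(1-\Pro)\mathcal E_iy_i-\sum_{i\geq k}\Lin^{k-1-i}\Pro\mathcal E_iy_i=O(\vartheta^k).
\]
By Proposition \ref{linear} (2), the linear map $e$ is onto the range of $\Pro$ when $\varepsilon$ is small. This range contains the eigenvector $\iota(\varphi)$. Choose $o$ with $e(o)=\iota(\varphi)$, and recall that $\vartheta<L^{-\Delta}$.
\end{proof}

We fix $\varepsilon$ so small that both lemmas hold and that all $K_k$ lie well inside the ball of Proposition \ref{estimate}.

\subsection*{The flow on a cylinder}

Consider the same gates on the cylinder of circumference $mL^n$. Let $\tilde K_k$, $0\leq k\leq n$, be the resulting activities.

At $s=1$ we also place sources with parameters $\lambda_i$ at distinct cells $L^nz_i$, $1\leq i\leq l$. The $i$-th source is chosen by Lemma \ref{source} for a field $\varphi_i$ of dimension $\Delta(i)\leq\Delta_*$. After $k$ steps, $\lambda_i$ occurs only in polymers containing $L^{n-k}z_i$. The activity therefore has degree at most one in each $\lambda_i$. For nonempty $S\subset\{1,\dots,l\}$ let $y_k^S$ be the coefficient of $\prod_{i\in S}\lambda_i$, multiplied by $\prod_{i\in S}L^{k\Delta(i)}$. Let $e_i$ be the translate of $\iota(\varphi_i)$ to the cell of the $i$-th source.

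\begin{lemma}\label{cylinder}
Suppose that $m$ and the mutual distances of the $z_i$ are at least $\rho$, where $\rho$ is sufficiently large in terms of the fields. Then, as $n\to\infty$, in every norm $\|\cdot\|_{\alpha'}$,
\[
\tilde K_n\to0\ \text{ uniformly in }s,\qquad y_n^{\{i\}}\to e_i,\qquad y_n^S\to0\ \text{ for }|S|\geq2 .
\]
\end{lemma}

\begin{proof}
Call a polymer \emph{wide} if it meets every column. Any other polymer lifts to the plane. By locality, $\tilde K_k$ and $y_k^{\{i\}}$ agree there with their planar counterparts. A wide polymer at step $k$ has at least $mL^{n-k}$ cells. So the wide part $K_k^w$ of $\tilde K_k$ satisfies, by \eqref{gain},
\[
\|K_{k+1}^w\|\leq C_\alpha\alpha^{-m}\big(\|K_k\|+\|K_k^w\|\big).
\]
If $C_\alpha\alpha^{-\rho}\leq\theta/2$, this gives $\|\tilde K_k\|\leq C\varepsilon\theta^k$.

Let $v_k^S$ be $y_k^S$ if $|S|\geq2$, and the wide part of $y_k^S$ if $|S|=1$. It is supported on polymers with at least $\rho L^{n-k}$ cells. By the chain rule,
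\begin{equation}\label{chain}
y_{k+1}^S=\prod_{i\in S}L^{\Delta(i)}\sum_{S=S_1\sqcup\dots\sqcup S_p}\RG^{(p)}(\tilde K_k)\big(y_k^{S_1},\dots,y_k^{S_p}\big).
\end{equation}
By Cauchy's estimates the derivatives are bounded from $\|\cdot\|_\alpha$ to $\|\cdot\|_{\alpha^2}$, and they are Lipschitz in $\tilde K_k$. The planar parts of the $y_k^{\{i\}}$ are bounded by Lemma \ref{source}. So if all $\|v_k^S\|\leq1$, then \eqref{gain} gives
\[
\|v_{k+1}^S\|\leq C\alpha^{-\rho L^{n-k-1}},
\]
with $C$ independent of $\rho$. The analogous bound holds at $k=0$. For large $\rho$ these bounds are at most $1$, so they hold for all $k$ by induction.

Put $a_r=\limsup_n\max_S\|v_{n-r}^S\|$. Then $a_r\leq C\alpha^{-\rho L^r}$. Evaluate the right side of \eqref{chain} at $\tilde K=0$, $y^{\{i\}}=e_i$ and $y^S=0$ for $|S|\geq2$. The result is again the same data: the $e_i$ are eigenvectors, and their rectangles are too far apart to merge. At step $n-r-1$ the actual data differ from these by at most $a_{r+1}+o(1)$. Hence $a_r\leq Ca_{r+1}$, with $C$ independent of $r$. So $a_r\leq C^{j+1}\alpha^{-\rho L^{r+j}}$ for all $j$, and $a_r=0$.

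We have proved convergence in $\|\cdot\|_\alpha$ at step $n-r$, for each fixed $r$. Applying Proposition \ref{estimate} (2) to the last $r$ steps gives convergence at step $n$ in the norm with weight $\alpha^{2^r}$.
\end{proof}

\subsection*{The transfer matrix}

For $N=mL^n$ consider the positive operators
\[
\mathbb T_s=c_N^{-1}\prod_j(D_j^s)^*\prod_jP_j^{s,b(s)}\prod_jD_j^s,\qquad U_s=\mathbb T_s^{L^n},\qquad \mathbb S=e^{-2\pi H/m}.
\]
They act on $\H$, depend norm continuously on $s$, and satisfy $U_0=\mathbb S$. Polymer activities control operator norms and not traces. We therefore reach the spectrum through generating functions. In the next two propositions $m$ and the $z_i$ are as in Lemma \ref{cylinder}.

\begin{proposition}\label{spectrum}
As $n\to\infty$, the $k$-th eigenvalue of $U_1$ converges to $e^{-2\pi\Delta_k/m}$, for every $k$.
\end{proposition}

\begin{proof}
Fix $R>2$. Modify the gates only in a \emph{range} of $TL^n$ rows, which becomes a range of $T$ rows after $n$ steps, and apply $\RG$ $n$ times. At each step the activity extends at most three rows beyond the range. The amplitude over the final range with three rows added at each end is $\mathbb S^3U_s^T\mathbb S^3$.

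\emph{The ends of the range.} By locality, the activity at step $k$ equals $\tilde K_k$ on polymers inside the range. The remainder $B_k$ is supported on polymers which leave the range and meet its first or last row. On polymers leaving through one end only, it does not depend on the position of the other end.

The activities $B_k$ need not be small, but their norms are bounded independently of $T$. Indeed, let $K^{\rm int}$ be the interior part at step $k$. A family of disjoint polymers contains at most $2N$ that meet the two extreme rows. So $t\mapsto\RG(K^{\rm int}+tB_k)$ is a polynomial of degree at most $2N$. Proposition \ref{estimate} bounds it for small complex $t$, and hence it is bounded at $t=1$. Increasing the weight in the last steps, as in Lemma \ref{cylinder}, we find the following. For every $\alpha'$ and all large $n$, $\|B_n\|_{\alpha'}$ is finite and bounded in $T$.

\emph{Decomposition at free rows.} Given a family of polymers at step $n$, call a row of the range \emph{free} if no polymer meets it. A free row contributes the factor $\mathbb S$, and polymers on different sides of it never touch. We introduce four sums of amplitudes, each over families that meet all of $k$ consecutive rows of the range:
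\begin{itemize}
\item $W_k$, for families between two free rows, with $W_0=1$;
\item $A_k$, for families before the first free row;
\item $A_k'$, for families after the last free row;
\item $Z_k$, for a range of $k$ rows with no free row.
\end{itemize}
Such a family has at least $k$ cells. With $\Gamma$ depending on $m$, we get
\[
\|W_k\|\leq(\Gamma/\alpha')^k\big(e^{mk\|\tilde K_n\|_{\alpha'}}-1\big),\qquad k\geq1 .
\]
The other three sums are bounded by $C_n(\Gamma e^m/\alpha')^k$ for large $n$. Choose $\alpha'\geq2R\Gamma e^m$. Then the generating functions $W(z),A(z),A'(z),Z(z)$ are holomorphic for $|z|<2R$. By Lemma \ref{cylinder}, $W(z)\to1$ uniformly for $|z|\leq R$ and $s\in[0,1]$. Summing over the positions of the free rows gives, for small $z$,
\begin{equation}\label{renewal}
\mathbb S^3(1-zU_s)^{-1}\mathbb S^3=A'(z)\,\mathbb G(z)\,A(z)+Z(z),\qquad
\mathbb G(z)=\big(1-z\mathbb SW(z)\big)^{-1}z\mathbb S .
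\end{equation}

\emph{Conclusion.} Since $\mathbb S$ is compact, the right side of \eqref{renewal} is meromorphic for $|z|<R$. The left side is holomorphic off the positive real axis. So the identity extends to that region of the disc.

Let $\mathcal K\subset(0,R)$ be a compact set on which $1-z\mathbb S$ is invertible. For large $n$ and all $s$, the right side is holomorphic near $\mathcal K$. The range of $\mathbb S^3$ is dense and $U_s$ is self-adjoint, so Stieltjes inversion shows that $U_s$ has no spectrum in $\{1/z:z\in\mathcal K\}$. The same argument applies to any interval $(0,z_0]$ with $z_0<1$.

Thus, for large $n$, the spectrum of $U_s$ above $2/R$ lies in arbitrarily small neighbourhoods of the eigenvalues of $\mathbb S$, for all $s\in[0,1]$. The spectral projection of each such neighbourhood is norm continuous in $s$. Its rank at $s=1$ is therefore the same as at $s=0$. As $R$ was arbitrary, the proposition follows.
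\end{proof}

In particular, for large $n$ the largest eigenvalue $u_n$ of $U_1$ is simple, and $u_n\to1$. Let $p_n$ be its eigenprojection. Fix a window of $T_0$ rows at the final scale which contains the rectangles $\Pi_{z_i}$. Let $Y_n$ be the product of the corresponding $T_0L^n$ rows $\mathbb T_1$, with the positive gate in the cell $L^nz_i$ replaced by the source term of $\varphi_i$, multiplied by $L^{n\Delta(i)}$.

\begin{proposition}\label{correlations}
As $n\to\infty$, $\Tr(p_nY_n)\to\langle\varphi_1(z_1)\cdots\varphi_l(z_l)\rangle_m$.
\end{proposition}

\begin{proof}
Keep the notation of the last proof, with $s=1$. Near $z=1$ the operator $z\mathbb SW(z)$ has one simple eigenvalue close to $1$. This eigenvalue is holomorphic in $z$ and converges to $z$ as $n\to\infty$. So $\mathbb G$ has a single simple pole there, and by \eqref{renewal} it is at $1/u_n$. The operator
\[
g_n=\lim_{z\to1/u_n}(1-zu_n)\mathbb G(z)
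\]
has rank one and converges to the projection onto $\Omega$. From \eqref{renewal},
\begin{equation}\label{residue}
0\neq\mathbb S^3p_n\mathbb S^3=A'(1/u_n)\,g_n\,A(1/u_n).
\end{equation}

Now take a range consisting of the window, $T$ rows before it and $T'$ rows after it. The bounds on the end terms hold also with sources, since the dependence on the $\lambda_i$ is polynomial. Cut each family at the last free row before the window and at the first free row after it. Summing with weights $z^Tz'^{T'}$ gives
\begin{multline*}
\mathbb S^3(1-z'U_1)^{-1}Y_n(1-zU_1)^{-1}\mathbb S^3\\
=A'(z')\mathbb G(z')\,\tilde Y_n(z,z')\,\mathbb G(z)A(z)+\cdots .
\end{multline*}
The omitted terms come from families with no free row on one side of the window. Each of them is holomorphic in $z$ or in $z'$ near $1/u_n$.

The function $\tilde Y_n$ sums the families between the two cuts that contain every source once. It is estimated in the same way as $W$. By Lemma \ref{cylinder} it converges, uniformly for $|z|,|z'|\leq2$, to the amplitude $Y_\infty$ of $e_1\otimes\dots\otimes e_l$ over the window.

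Take residues in both variables. Both $p_n$ and $g_n$ have rank one, so \eqref{residue} gives
\[
\Tr(p_nY_n)=\Tr\big(g_n\tilde Y_n(1/u_n,1/u_n)\big)\longrightarrow\langle\Omega,Y_\infty\Omega\rangle .
\]
If each $e_i$ is replaced by the translate of $\iota\Phi(\delta_{s_i}b_i)$, the last expression becomes \eqref{corr}. Comparing coefficients completes the proof.
\end{proof}

\subsection*{The scaling limit}

Let $\mathsf P$ and $\mathsf E$ be positive semidefinite matrices on $\C^d\otimes\C^d$. On a ring of $2N$ spins $\C^d$ they define the transfer matrix
\[
\mathsf T_N=\prod_{j\in\Z/N\Z}\mathsf E_{2j,2j+1}\prod_{j\in\Z/N\Z}\mathsf P_{2j-1,2j}.
\]
It is a product of two positive matrices, so it has eigenvalues $t_0(N)\geq t_1(N)\geq\dots\geq0$. The trace $\Tr\mathsf T_N^M$ is the partition function of a vertex model with $d$ states per link, on a torus of $N\times M$ cells.

Given matrices $O_i$ on $\C^d\otimes\C^d$ and distinct cells $y_i$, replace $\mathsf P$ by $O_i$ in the cell $y_i$ and divide by $\Tr\mathsf T_N^M$. The limit as $M\to\infty$ is denoted by $\langle O_1(y_1)\cdots O_l(y_l)\rangle_N$. It exists when $t_0(N)>t_1(N)$.

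\begin{theorem}\label{main}
Let $\A$ be a completely rational conformal net whose sectors have finite-dimensional $L_0$-eigenspaces, and let $\Delta_*>0$. There are an integer $d$ and positive semidefinite matrices $\mathsf P,\mathsf E$ on $\C^d\otimes\C^d$ with the following properties. Let $L=3125$, let $m$ be any positive integer, and let $N=mL^n$.
\begin{itemize}
\item[$(1)$] If $\Delta_0,\Delta_1,\dots$ are the scaling dimensions of the diagonal theory of $\A$, with multiplicities, then for every $k$
\[
\lim_{n\to\infty}\frac N{2\pi}\log\frac{t_0(N)}{t_k(N)}=\Delta_k .
\]
\item[$(2)$] To every scaling field $\varphi$ of dimension at most $\Delta_*$ there corresponds a matrix $O_\varphi$, independent of $m$ and $n$. For all such fields $\varphi_i$, of dimensions $\Delta(i)$, and all distinct points $z_i\in(\R/m\Z)\times\R$ with coordinates in $\Z[1/L]$,
\[
\lim_{n\to\infty}L^{n\sum_i\Delta(i)}\big\langle O_{\varphi_1}(L^nz_1)\cdots O_{\varphi_l}(L^nz_l)\big\rangle_N
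=\langle\varphi_1(z_1)\cdots\varphi_l(z_l)\rangle_m .
\]
\end{itemize}
\end{theorem}

\begin{proof}
By Proposition \ref{sites}, $\H$ is the tensor product of $4N$ copies of the space on which $F_0$ acts irreducibly. Let spin $i$ be the range of $Q_{2i}Q_{2i+1}$ in the two corresponding copies, so that $d=(\operatorname{rank}Q)^2$. Again by Proposition \ref{sites}, the gates of type $P_j$ lie in $F_{4j-2}\vee\dots\vee F_{4j+1}$, and those of type $D_j$ lie in $F_{4j}\vee\dots\vee F_{4j+3}$.

Let $\mathsf P$ be the compression of $P_0^{1,b(1)}$ to the spins $-1,0$. Let $\mathsf E$ be the compression of $D_0^1(D_0^1)^*$ to the spins $0,1$. Let $O_\varphi$ be the compression of $(G_0^1)^*oG_0^1$ to the spins $-1,0$, with $o$ as in Lemma \ref{source}. These matrices do not depend on $N$.

At $s=1$ we have $D_j^1=Q_j^DD_j$ and $G_j^1=G_jQ_j^P$. The product of all the $Q_j^P$ and $Q_j^D$ is $\mathbb Q=\prod_kQ_k$, the projection onto the spin chain. Hence
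\[
c_N\mathbb T_1=\prod_j(D_j^1)^*\;\mathbb Q\Big(\prod_jP_j^{1,b(1)}\Big)\mathbb Q\;\prod_jD_j^1 ,
\]
and the same holds for rows containing sources. By cyclicity, $c_N\mathbb T_1$ and $\mathsf T_N$ have the same nonzero eigenvalues, with multiplicities. The traces of products of rows, with or without sources, also agree. In particular the left side of (2), before the limit, is $u_n^{-T_0}\Tr(p_nY_n)$.

Both statements are unchanged if $(m,z_i,n)$ is replaced by $(L^rm,L^rz_i,n-r)$. We may thus assume that the $z_i$ are cells and that the hypothesis of Lemma \ref{cylinder} holds. Now (1) follows from Proposition \ref{spectrum}, and (2) from Proposition \ref{correlations}.
\end{proof}

\begin{remark}\label{limits}
\begin{itemize}
\item[(1)] The limit is taken along the sequences $N=mL^n$, as is usual for block renormalization. We do not prove convergence along all integers $N$.
\item[(2)] The gates are positive as operators, which is what reflection positivity in the time direction requires. Their entries need not be positive numbers. We also do not construct a nearest-neighbour Hamiltonian with the same limit.
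\item[(3)] The dimension $d$ depends on $\A$ and $\Delta_*$, and the proof gives no bound on it. The model is fine-tuned, and symmetries of the continuum theory are not imposed on it. The theorem says nothing about the scaling limit of a lattice model given in advance.
\item[(4)] A marginal operator causes no difficulty, because the counterterm $b(1)$ removes every direction that decays more slowly than $\theta^k$. The diagonal form of the theory was used only through (B1)--(B4). The proof applies to any theory with these properties.
\end{itemize}
\end{remark}

\end{document}
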